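\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\RR{{\mathbb R}}
\def\FF{{\mathbb F}}
\def\ZZ{{\mathbb Z}}
\def\Exp{{\mathbb E}}
\def\eps{\varepsilon}
\def\op{{\mathrm{op}}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\rank{\operatorname{rank}}
\def\Tr{\operatorname{Tr}}

\title{Explicit Gluskin Spaces via Sparse Recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in deterministic polynomial time, two symmetric polytopes in
$\RR^n$, each with at most $4n$ vertices, whose Banach--Mazur distance is
$n^{1-o(1)}$. The exponent is optimal. Such pairs were known to exist by
Gluskin's probabilistic argument, but the explicit examples known to us stop
at order $\sqrt n$. We also give a pair in closed form at distance
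$n^{3/4-\eps}$. The vertices are the columns of structured sensing matrices,
and the proofs rest on the stability of $\ell_1$-minimization for these
matrices.
\end{abstract}

\section{Introduction}\label{s:intro}

Many of the extremal objects of high-dimensional geometry are known to exist
only because a random choice produces them. A basic example is a pair of
$n$-dimensional normed spaces that are as far from each other as possible.

The Banach--Mazur distance $d(X,Y)$ is the infimum of $\|T\|\,\|T^{-1}\|$ over
all isomorphisms $T:X\to Y$. John's theorem~\cite{John} gives $d(X,Y)\le n$.
The classical spaces stay far below this bound. One has
$d(\ell_1^n,\ell_2^n)=\sqrt n$, and any two spaces with $1$-symmetric bases are
within distance $C\sqrt n$~\cite{TJ}. In 1981 Gluskin~\cite{Glu} proved that two
independent random polytopes with $O(n)$ vertices are at distance at least
$cn$. His method has since supplied many other extremal spaces~\cite{MTJ}, and
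it is a long-standing problem to replace these random constructions by explicit
ones; see~\cite{Sza} for a discussion. To our knowledge, no explicit sequence of
pairs with $d(X,Y)/\sqrt n\to\infty$ has been given.

Neighboring problems have seen more progress. Explicit or partly derandomized
Euclidean subspaces of $\ell_1^n$ are constructed in~\cite{Ind,GLR,GLW,IS}.
Explicit restricted isometries beyond the square-root barrier are due to
Bourgain et al.~\cite{BDFKK} and, with exponent $2/3$, to K\"ummerle and
Mixon~\cite{KM}. These results concern the action of one matrix on all vectors.
A lower bound on $d(X,Y)$ has to exclude all matrices $T$.

Related sensing matrices appear in the analysis of MIMO radar by Strohmer and
Friedlander~\cite{SF}. They assemble a large sensing matrix, through Kronecker
products, from a fixed array geometry and a small set of waveforms. They bound
its operator norm by exhibiting a block-diagonal structure, bound its coherence
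through the waveforms, and deduce that $\ell_1$-methods recover sparse vectors
stably. Here we use stable recovery to separate normed spaces.

The link is as follows. Let the unit ball of $Y$ be the symmetric convex hull of
the columns of a sensing matrix $A$, and let $T:X\to Y$. For each vertex $x$ of
the unit ball of $X$ we regard $Tx$ as a measurement and decode it by
$\ell_1$-minimization. If a few vertices satisfy a linear relation, then stable
recovery forces the decoded vectors to satisfy it approximately. For a suitable
$X$ these short relations are so restrictive that most singular values of $T$
must be small. A second argument does the same for $T^{-1}$, and the two
estimates multiply. We obtain two results.

\begin{itemize}
\item For every $\eps>0$, the polytope spanned by Kronecker products of short
binary waveforms and the polytope spanned by an incoherent family of long
waveforms can be put at distance $c_\eps n^{3/4-\eps}$
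(Theorem~\ref{th:kron}). Both are given by formulas.

\item When the Kronecker geometry is replaced by an expander graph, the distance
becomes $n^{1-o(1)}$, in every large dimension and with at most $4n$ vertices
(Theorem~\ref{th:main}). This is our main result. It attains Gluskin's exponent
explicitly, although it does not give his bound $cn$.
\end{itemize}

Several tools are borrowed. Placing a small code at the vertices of an expander
goes back to Tanner~\cite{Tan} and Sipser and Spielman~\cite{SS}. Its use over
the reals, including the proof of Lemma~\ref{le:sparse}, is due to Guruswami,
Lee, Razborov and Wigderson~\cite{GLR,GLW}. Tensor products of Euclidean
sections appear in~\cite{IS}. Studying a quotient map through the failure of a
lifting to be linear is familiar from the theory of twisted sums~\cite{Kal}.
Lemma~\ref{le:boundary} is a Euclidean relative of small-set boundary
expansion~\cite{HL}, and Lemma~\ref{le:compress} uses polynomial approximation
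as in~\cite{DMS}.

Section~\ref{s:setup} defines the two pairs of spaces. The Kronecker pair is
treated in Section~\ref{s:kron} and the expander pair in Section~\ref{s:exp}.
Section~\ref{s:conclusion} states what remains open. The appendices contain the
quoted results and two elementary recovery inequalities.

\subsection{Notation}

All spaces are real. We write $\|A\|_\op$ and $\|A\|_F$ for the Euclidean
operator norm and the Frobenius norm. Without a subscript, $\|T\|$ is the norm of
$T$ as a map between the normed spaces under discussion. The coherence $\mu(A)$
of a matrix with unit columns is the largest modulus of an inner product of two
different columns.

For an index set $J$, the vector $u_J$ agrees with $u$ on $J$ and vanishes
elsewhere. A vector is $K$-sparse if it has at most $K$ nonzero entries, and
$\sigma_K(u)$ is the Euclidean distance from $u$ to the $K$-sparse vectors. The
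unit ball of $\ell_1^M$ is $B_1^M$. The letters $c,C$ denote positive absolute
constants, which may change from line to line.

\section{Problem formulation and the two models}\label{s:setup}

The space \emph{generated} by a matrix $A$ with $M$ columns is the range of $A$
with unit ball $A(B_1^M)$. Its norm is
\begin{equation}\label{eq:bp}
\|y\|=\min\{\|u\|_1:\ Au=y\}.
\end{equation}
We call a sequence of spaces \emph{explicit} if a deterministic algorithm writes
down a generating matrix in time polynomial in the dimension.

\subsection{The Kronecker model}\label{ss:kron}

Let $q$ be a power of two and let $\Tr:\FF_q\to\FF_2$ be the trace. For $h\ge1$
let $\cB_h(q)$ be the family of the $q^h$ unit vectors
\[
s_f=q^{-1/2}\big((-1)^{\Tr f(\xi)}\big)_{\xi\in\FF_q},\qquad
f(\xi)=\sum_{i=1}^h f_i\,\xi^{2i-1},\quad f_i\in\FF_q .
\]
These are the dual BCH waveforms. Their properties are recalled in
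Lemma~\ref{le:bch}.

Fix $L\ge2$ and put $n=q^L$. The space $X$ is generated by the $n^2$ vectors
\[
s_1\otimes\cdots\otimes s_L\in\RR^n,\qquad s_1,\dots,s_L\in\cB_2(q).
\]
The space $Y$ is generated by the $n\times n^L$ matrix whose columns are the
members of $\cB_L(n)$.

\subsection{The expander model}\label{ss:exp}

Let $\rho,\beta,k_0$ be the absolute constants of Lemma~\ref{le:gadget}. For
integers $k\ge k_0$ and $m\ge2$ put
\[
b=64^k,\quad \lambda=50^k,\quad r=\rho b,\quad t=\beta b,\quad
N=2bm^2,\quad w=\frac{m^2}{b}=\frac{N}{2b^2}.
\]
Since $64/50>5/4$, we may enlarge $k_0$ so that
\begin{equation}\label{eq:tlambda}
t\ge 2\lambda\,(5/4)^k .
\end{equation}

The waveforms are four $r\times b$ matrices $Q_1,\dots,Q_4$ with entries
$\pm b^{-1/2}$. We take the lexicographically first quadruple such that
\begin{itemize}
\item[(Q1)] the $r$ singular values of each $Q_a$ lie in $[0.9,1.1]$;
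\item[(Q2)] $Q=[Q_1\ Q_2\ Q_3\ Q_4]$ satisfies
$\frac12\sqrt\rho\,\|u\|_2\le\|Qu\|_2\le2\sqrt\rho\,\|u\|_2$ for all $4t$-sparse $u$.
\end{itemize}

The geometry is a $b$-regular bipartite multigraph whose left and right sides
are copies of $\ZZ_m^2$. Its biadjacency matrix is the $2k$-th power of the
Margulis matrix of Theorem~\ref{th:margulis}. Let $E$ be its edge set, and order
the edges at each vertex. For $f\in\RR^E$ let $f|_v\in\RR^b$ list the values of
$f$ on the edges at the vertex $v$. We define a $\rho N\times N$ matrix $F$,
acting on pairs $(f_1,f_2)\in\RR^E\times\RR^E=\RR^N$, by
\begin{equation}\label{eq:F}
\big(F(f_1,f_2)\big)_v=
\begin{cases}
Q_1f_1|_v+\frac1{10}Q_2f_2|_v&\text{if $v$ is a left vertex,}\\[2pt]
\frac1{10}Q_1f_1|_v+Q_2f_2|_v&\text{if $v$ is a right vertex.}
\end{cases}
\end{equation}
Thus each vertex owns $r$ rows of $F$, and each edge carries two columns. The
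matrix $F'$ is defined in the same way from $Q_3,Q_4$. Both have full row rank,
by Lemma~\ref{le:opnorm} below.

Let $P$ be the orthogonal projection of $\RR^N$ onto $\ker F$, and put
\begin{equation}\label{eq:H}
H=F^T(F'F'^T)^{-1}F,\qquad A=[\,I\ \ H\,].
\end{equation}
We denote by $X(k,m)$ the space generated by $P$, and by $Y(k,m)$ the space
generated by $A$. Their dimensions are $(1-\rho)N$ and $N$. Both carry the
Euclidean structure of $\RR^N$.

The two spaces will be built on different graphs. Given a large $n$, let
\[
k_Y=\big\lfloor\tfrac12\log_{64}\log n\big\rfloor,\qquad
k_X=\big\lfloor\sqrt{k_Y}\big\rfloor .
\]
For each of these values take the largest $m$ with $N\le n$. We mark the
resulting parameters by the subscripts $X$ and $Y$, and note that
$N_X,N_Y\ge0.99n$ for large $n$. Finally, set $X_0=X(k_X,m_X)$,
$Y_0=Y(k_Y,m_Y)$ and
\begin{equation}\label{eq:spaces}
X_n=X_0\oplus_1\ell_1^{\,n-\dim X_0},\qquad
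Y_n=Y_0\oplus_1\ell_1^{\,n-\dim Y_0}.
\end{equation}

\section{The distance in the Kronecker case}\label{s:kron}

\begin{theorem}\label{th:kron}
Let $L\ge2$, let $q$ be a power of two, and let $X,Y$ be the spaces of dimension
$n=q^L$ from Subsection~\ref{ss:kron}. Then
\[
d(X,Y)\ge\frac{3^{-L}}{38}\;n^{\frac34-\frac{3}{2L}} .
\]
\end{theorem}

\noindent{\bf Remark:}
\begin{itemize}
\item[(i)] For fixed $L$ both spaces are explicit. The exponent exceeds $1/2$ as
soon as $L\ge7$.
\item[(ii)] The recovery theorem used in~\cite{SF} assumes random supports and
phases. Our coefficient vectors depend on an arbitrary operator $T$, so we use
the coherence through the worst-case inequality of Lemma~\ref{le:recovery}(a).
\end{itemize}

In this section $A$ is the matrix that generates $Y$, and
$\mu=2L/\sqrt n$. Lemma~\ref{le:bch} gives $\mu(A)\le\mu$. We first prove an
inequality for scalar functions on the vertices of $X$, and then apply it to each
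coordinate of the decoded vectors.

Give $\Omega=\cB_2(q)^L$ the uniform probability measure. For a function $g$ on
$\Omega$ and $1\le a\le L$ define
\[
(\cP_ag)(s_1,\dots,s_L)=q\,\Exp_{s'}\,\langle s_a,s'\rangle\,
g(s_1,\dots,s_{a-1},s',s_{a+1},\dots,s_L).
\]
Since $\Exp\,ss^T=I/q$, this is the orthogonal projection of $L^2(\Omega)$ onto
the functions that are linear in $s_a$. The projections $\cP_a$ commute.

\begin{lemma}\label{le:scalar}
Every $g:\Omega\to\RR$ satisfies
\[
\|g\|_{L^2}^2\le3^L\Big(2\|g\|_{L^1}^2+8\sum_{a=1}^L\|g-\cP_ag\|_{L^2}^2\Big).
\]
\end{lemma}

\begin{proof}
The function $p=\cP_1\cdots\cP_Lg$ is multilinear. Write
$p=\sum_i\sqrt q\,s_1(i)\,p_i(s_2,\dots,s_L)$. Lemma~\ref{le:bch}, Minkowski's
inequality and induction on $L$ give
\[
\Exp p^4\le3\,\Exp\Big(\sum_ip_i^2\Big)^2
\le3\Big(\sum_i\|p_i\|_{L^4}^2\Big)^2\le3^L\|p\|_{L^2}^4 .
\]
H\"older's inequality $\|p\|_{L^2}^3\le\|p\|_{L^1}\|p\|_{L^4}^2$ now yields
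$\|p\|_{L^2}\le3^{L/2}\|p\|_{L^1}$. Hence
\[
\|g\|_{L^2}\le3^{L/2}\big(\|g\|_{L^1}+2\|g-p\|_{L^2}\big).
\]
We square this and use $I-\cP_1\cdots\cP_L\preceq\sum_a(I-\cP_a)$, which holds
for commuting orthogonal projections.
\end{proof}

\begin{lemma}\label{le:kronT}
If $T:X\to Y$ has $\|T\|\le1$, then there is an orthogonal projection $\Pi$ of
rank at least $n/2$ with
\[
\|\Pi T\|_\op\le19\cdot3^{L/2}L\sqrt q\;n^{-1/4}.
\]
\end{lemma}

\begin{proof}
For $(s_1,\dots,s_L)\in\Omega$ put $x=s_1\otimes\cdots\otimes s_L$, and let $u$
be a minimizer in~\eqref{eq:bp} for $y=Tx$. Then $u$ is a vector-valued function
on $\Omega$, with $Au=Tx$ and $\|u\|_1\le1$ at every point.

The function $Tx$ is linear in $s_a$, so $A(u-\cP_au)=0$. Moreover,
\[
\|u-\cP_au\|_1\le1+q\,\Exp_{s'}|\langle s_a,s'\rangle|\le2\sqrt q .
\]
Lemma~\ref{le:recovery}(a) therefore gives $\|u-\cP_au\|_2^2\le4q\mu$ at every
point.

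The coordinates $u_j$ satisfy $\sum_j\|u_j\|_{L^1}\le1$, so the set
$J=\{j:\|u_j\|_{L^1}>4/n\}$ has at most $n/4$ elements. Summing
Lemma~\ref{le:scalar} over $j\notin J$, we obtain
\[
\Exp\|u_{J^c}\|_2^2\le3^L(8/n+32Lq\mu).
\]
Let $\Pi_0$ project onto the orthogonal complement of the columns of $A$ indexed
by $J$. Since $\Exp\,xx^T=I/n$, a second use of Lemma~\ref{le:recovery}(a) gives
\[
\frac1n\|\Pi_0T\|_F^2=\Exp\|\Pi_0Au_{J^c}\|_2^2
\le\Exp\|u_{J^c}\|_2^2+\mu\le41\cdot3^LLq\mu=:\eta^2 .
\]
At most $n/4$ singular values of $\Pi_0T$ exceed $2\eta$. Removing the
corresponding left singular vectors from the range of $\Pi_0$ leaves a
projection $\Pi$ of rank at least $n/2$ with $\|\Pi T\|_\op\le2\eta$. It remains
to insert the value of $\mu$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{th:kron}:}
Let $T:X\to Y$ be invertible with $\|T\|=1$, and take $\Pi$ from
Lemma~\ref{le:kronT}. Let $y$ be a uniformly random column of $A$. Since
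$\|T^{-1}y\|_X\le\|T^{-1}\|$, we have
\[
\|\Pi y\|_2^2=\langle\Pi T(T^{-1}y),y\rangle
\le\|T^{-1}\|\max_x|\langle\Pi Tx,y\rangle|,
\]
where $x$ runs over the $n^2$ unit vectors that generate $X$. The left side has
mean $\rank\Pi/n\ge1/2$. By Lemma~\ref{le:bch} and $(2L-1)!!\le L^L$,
\[
\Exp\max_x|\langle\Pi Tx,y\rangle|
\le\Big(\sum_x\Exp\langle\Pi Tx,y\rangle^{2L}\Big)^{\frac1{2L}}
\le n^{1/L}\sqrt{L/n}\;\|\Pi T\|_\op .
\]
As $\sqrt q=n^{1/(2L)}$, we arrive at
\[
\tfrac12\le19\cdot3^{L/2}L^{3/2}\,n^{\frac3{2L}-\frac34}\,\|T^{-1}\|.
\]
The theorem follows because $L^3\le3^L$ for every integer $L\ge2$.
\hfill$\square$

\section{The distance in the expander case}\label{s:exp}

\begin{theorem}\label{th:main}
There are absolute constants $C,n_0$ such that for every $n\ge n_0$ the
$n$-dimensional spaces in~\eqref{eq:spaces} satisfy
\[
d(X_n,Y_n)\ge n^{\,1-C/\sqrt{\log\log n}} .
\]
Up to isometry, each of the two spaces is generated by a rational matrix with $n$
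rows and at most $2n$ columns. A deterministic algorithm computes these matrices
in time polynomial in $n$.
\end{theorem}

\noindent{\bf Remark:}
\begin{itemize}
\item[(i)] By John's theorem the bound is optimal up to the factor $n^{o(1)}$.
The result is asymptotic, and the $n_0$ given by our proof is very large.
\item[(ii)] Duality preserves the distance. We therefore also get two explicit
$n$-dimensional subspaces of $\ell_\infty^{2n}$ at distance $n^{1-o(1)}$.
\item[(iii)] The only search in the construction is over sign matrices with
$O(\log n)$ entries.
\item[(iv)] The two spaces play different roles. All linear relations among the
generators of $X_0$ are combinations of short ones, namely the rows of $F$. The
generators of $Y_0$ satisfy no short relation.
\end{itemize}

We shall show that every operator between $X_0$ and $Y_0$, in either direction,
is the sum of an operator of low rank and an operator of small Frobenius norm.
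Two estimates for the sensing matrices come first. One locates their singular
values, and the other bounds them from below on sparse vectors. Up to and
including Lemma~\ref{le:compress}, the parameters $k\ge k_0$ and $m$ are
arbitrary.

\begin{lemma}\label{le:opnorm}
The $\rho N$ singular values of $F$, and those of $F'$, lie in $[3/4,5/4]$.
Consequently $\|[F\ F']\|_\op\le2$ and $\|H\|_\op\le3$.
\end{lemma}

\begin{proof}
Write~\eqref{eq:F} as $F=F_0+\frac1{10}F_1$. In $F_0$ the left vertices see only
$f_1$ and the right vertices see only $f_2$. After a permutation of its columns,
$F_0$ is therefore the block-diagonal matrix $(I\otimes Q_1)\oplus(I\otimes Q_2)$.
The same holds for $F_1$, with $Q_1$ and $Q_2$ exchanged. By (Q1) the singular
values of $F$ lie in $[0.79,1.21]$. The argument for $F'$ is identical.
\end{proof}

For a vertex set $W$ let $e(W)$ be the number of edges with both ends in $W$.
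Suppose that $W$ has $a_1$ left and $a_2$ right vertices. Splitting the two
indicator vectors into constant and mean-zero parts, we get from
Theorem~\ref{th:margulis} that $e(W)\le ba_1a_2/m^2+\lambda\sqrt{a_1a_2}$.
In particular,
\begin{equation}\label{eq:mixing}
e(W)\le\lambda|W|\qquad\text{whenever }|W|\le2w .
\end{equation}

\begin{lemma}\label{le:sparse}
Let $G=[F\ F']$ and $\Delta=C_1N^{C_1/k}$, where $C_1\ge1$ is a suitable absolute
constant. If the nonzero entries of $g\in\RR^{2N}$ are carried by at most $w$
edges, then $\|g\|_2\le\Delta\|Gg\|_2$.
\end{lemma}

\begin{proof}
Let $E_0$ be the set of these edges. Given $E_i$, let $W_i$ be the set of
vertices that meet more than $t$ edges of $E_i$, and let $E_{i+1}$ consist of the
edges of $E_i$ with both ends in $W_i$. Then $|W_i|\le2|E_i|/t\le2w$. By
\eqref{eq:mixing} and~\eqref{eq:tlambda}, $|E_{i+1}|\le(4/5)^k|E_i|$. So
$E_\ell$ is empty for some $\ell\le1+C(\log N)/k$.

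Let $g_i$ be the part of $g$ carried by $E_i$, and put $\theta=\sqrt\rho/20$. A
vertex outside $W_i$ sees at most $4t$ nonzero entries of $g_i$, and every edge of
$E_i\setminus E_{i+1}$ meets such a vertex. Applying (Q2) at these vertices gives
\[
\|Gg_i\|_2\ge\theta\|g_i-g_{i+1}\|_2 .
\]
Since $\|G\|_\op\le2$, it follows that
$\|Gg_{i+1}\|_2\le(1+2/\theta)\|Gg_i\|_2$. Therefore
\[
\|g\|_2\le\sum_{i<\ell}\|g_i-g_{i+1}\|_2
\le\frac1\theta\sum_{i<\ell}(1+2/\theta)^i\|Gg\|_2
\le(1+2/\theta)^\ell\|Gg\|_2. \qedhere
\]
\end{proof}

We next show that the lower bound of Lemma~\ref{le:opnorm} survives the removal
of a part of the graph. Call a vertex set $W$ \emph{closed} if every vertex
outside $W$ has at most $t$ edges into $W$. Intersections of closed sets are
closed. Hence every $W$ has a smallest closed superset $\overline W$, and
$\overline W$ increases with $W$.

Let $J(W)\subset\{1,\dots,N\}$ be the set of coordinates carried by edges that
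meet $W$, so that $|J(W)|\le2b|W|$. For $z\in\RR^{\rho N}$ let $z_W$ be the part
of $z$ owned by the vertices in $W$.

\begin{lemma}\label{le:boundary}
\textup{(a)} If $|W|\le w$, then $|\overline W|\le2|W|$. In particular, every set
of $s\le w$ coordinates lies in $J(W')$ for a closed set $W'$ with $|W'|\le2s$.

\textup{(b)} If $W$ is a union of two closed sets, then
\[
\|z_{W^c}\|_2\le2\,\big\|(F^Tz)_{J(W)^c}\big\|_2\qquad\text{for all }z .
\]
\end{lemma}

\begin{proof}
(a) The empty set is closed, so assume $W\neq\emptyset$. We reach $\overline W$
by adding, one at a time, vertices with more than $t$ edges into the current set.
After $|W|$ additions we would have a set of size $2|W|$ that spans more than
$t|W|\ge2\lambda|W|$ edges, contrary to~\eqref{eq:mixing}. For the second claim,
take the closure of the left ends of the edges that carry the given coordinates.

(b) Put $z'=z_{W^c}$. The rows owned by $W$ are supported in $J(W)$, so $F^Tz$
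and $F^Tz'$ agree outside $J(W)$. An edge that meets $W$ has at most one end
outside $W$, and a vertex outside $W$ sees at most $4t$ coordinates of $J(W)$.
Thus the upper bound in (Q2) gives
\[
\|(F^Tz')_{J(W)}\|_2\le2\sqrt\rho\,\|z'\|_2\le\tfrac14\|z'\|_2 .
\]
On the other hand, $\|F^Tz'\|_2\ge\frac34\|z'\|_2$ by Lemma~\ref{le:opnorm}.
\end{proof}

The next lemma says that neither the kernel nor the row space of $A$ comes close
to a sparse vector. Together with $\|A\|_\op\le4$, it is what we need to know
about $H$.

\begin{lemma}\label{le:spread}
Let $A$ be as in~\eqref{eq:H} and $K=\lfloor N/(4b^3)\rfloor$. Every $f$ in the
kernel or in the row space of $A$ satisfies $\|f\|_2\le25\Delta\,\sigma_K(f)$.
\end{lemma}

\begin{proof}
Since $H$ is symmetric, $f$ has the form $(-Hu,u)$ or $(u,Hu)$. Put
$\delta=\sigma_K(f)$. By Lemma~\ref{le:boundary}(a) there is a closed set $W$ with
$|W|\le2K$ such that both $u$ and $Hu$ have norm at most $\delta$ outside $J(W)$.

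Let $z=(F'F'^T)^{-1}Fu$. Then $F^Tz=Hu$, and Lemma~\ref{le:boundary}(b) gives
$\|z_{W^c}\|_2\le2\delta$. Consider
\[
g=(u,\,-F'^Tz),\qquad g_0=(u_{J(W)},\,-F'^Tz_W).
\]
We have $Gg=0$ and $\|g-g_0\|_2\le3\delta$. The vector $g_0$ is carried by the
edges that meet $W$, and there are at most $2bK\le w$ of them. By
Lemma~\ref{le:sparse},
\[
\|g_0\|_2\le\Delta\|G(g_0-g)\|_2\le6\Delta\delta .
\]
Hence $\|u\|_2\le7\Delta\delta$ and
$\|f\|_2\le\sqrt{10}\,\|u\|_2\le25\Delta\delta$.
\end{proof}

For the space $X(k,m)$ we need an estimate in the opposite direction. For a
closed set $W$ let $P_W$ be the orthogonal projection onto
\[
\cC_W=\{f\in\ker F:\ f_{J(W)}=0\}.
\]
Thus $P_\emptyset=P$. We show that $P_W$ maps sparse vectors to nearly sparse
ones. It is essential that the error is measured against $\|P_Wu\|_2$, which can
be much smaller than $\|u\|_2$.

\begin{lemma}\label{le:compress}
Let $W$ be closed, let $j\ge1$ be an integer, and put $D=2(2b)^{j+1}$. If $u$ is
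$s$-sparse with $s\le w$, then
\[
\sigma_{Ds}(P_Wu)\le3\,(3/4)^j\,\|P_Wu\|_2 .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ vanishes on $J(W)$, and we work in the coordinates outside
$J(W)$. Let $F_W$ be obtained from $F$ by deleting the rows owned by $W$ and the
columns in $J(W)$. Then $\cC_W=\ker F_W$. By Lemmas~\ref{le:opnorm}
and~\ref{le:boundary}(b), the nonzero singular values of $F_W$ lie in $[1/2,5/4]$.

Write $f=P_Wu=u-F_W^Tz$, where $z$ vanishes on $W$. Choose a closed set $W'$ with
$|W'|\le2s$ such that $u$ is supported in $J(W')$. Split $z=z'+z''$ with
$z'=z_{W'}$. Outside $J(W\cup W')$ we have $F^Tz=-f$. So
Lemma~\ref{le:boundary}(b), applied to $W\cup W'$, gives $\|z''\|_2\le2\|f\|_2$.
The vector
\[
u'=u-F_W^Tz'=f+F_W^Tz''
\]
is supported in $J(W')$.

The matrix $R=I-F_W^TF_W$ fixes $f$. It preserves the range of $F_W^T$ and has
norm at most $3/4$ there. Therefore
\[
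\|R^ju'-f\|_2\le(3/4)^j\|F_W^Tz''\|_2\le3\,(3/4)^j\|f\|_2 .
\]
Finally, $R^ju'$ is supported in $J(W'')$, where $W''$ is the set of vertices
within distance $j$ of $W'$. We have $|J(W'')|\le2b\cdot2s(b+1)^j\le Ds$.
\end{proof}

We now return to $X_0$ and $Y_0$. From here on, $F$, $P$, $P_W$ and $J(W)$ belong
to the graph of $X_0$, while $A$ and $K$ belong to the graph of $Y_0$. Put
$\Gamma=25\Delta_Y$ and $\eps_n=(\log\log n)^{-1/2}$. For large $n$, the choice of
$k_X$ and $k_Y$ gives
\begin{equation}\label{eq:sizes}
\Delta_X\le n^{C\eps_n},\quad
\Gamma\le n^{C\eps_n^2},\quad
\log b_X\le\frac C{\eps_n},\quad
\frac nK\le C(\log n)^{3/2},\quad
K\le w_X .
\end{equation}
The first of our two decompositions parallels Lemma~\ref{le:kronT}.

\begin{lemma}\label{le:XY}
Every $T:X_0\to Y_0$ can be written as $T=T_1+T_2$ with $\rank T_1\le n/4$ and
$\|T_2\|_F\le n^{C\eps_n}\|T\|$.
\end{lemma}

\begin{proof}
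Assume $\|T\|=1$. Decoding each column of $TP$ by~\eqref{eq:bp}, we obtain a
matrix $U$ with $AU=TP$ whose columns have $\ell_1$-norm at most $1$.

Since $PF^T=0$, the columns of $UF^T$ lie in $\ker A$. The rows of $F$ have
$\ell_1$-norm at most $2\sqrt{b_X}$, and hence so do the columns of $UF^T$. There
are at most $n$ of these columns. By Lemmas~\ref{le:spread}
and~\ref{le:recovery}(b),
\begin{equation}\label{eq:defect}
\|UF^T\|_F\le2\Gamma\sqrt{b_X\,n/K}.
\end{equation}

Now consider the rows of $U$. Their $\ell_1$-norms add up to at most $n$. Write
$U=U_1+U_2$, where $U_1$ keeps the rows of $\ell_1$-norm larger than $4$. Then
$\rank U_1\le n/4$, and the squared $\ell_1$-norms of the rows of $U_2$ add up to
at most $4n$.

Since $K\le w_X$, Lemma~\ref{le:sparse} applies to $(u_0,0)$, where $u_0$ is a
best $K$-sparse approximation of an arbitrary $u\in\RR^{N_X}$. This gives
\[
\|u\|_2\le\sigma_K(u)+\Delta_X\|Fu_0\|_2
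\le\Delta_X\Big(\|Fu\|_2+\frac{3\|u\|_1}{\sqrt K}\Big).
\]
We apply this to each row of $U_2$ and use~\eqref{eq:defect}:
\[
\|U_2\|_F\le\Delta_X\big(2\Gamma\sqrt{b_X}+6\big)\sqrt{n/K}.
\]
On $X_0=\ker F$ we have $T=AU$. Let $T_i$ be the restriction of $AU_i$ to $X_0$.
The claim follows from $\|A\|_\op\le4$ and~\eqref{eq:sizes}.
\end{proof}

In the other direction we shall meet a matrix whose columns are nearly sparse by
Lemma~\ref{le:compress}, and whose rows are far from sparse by
Lemma~\ref{le:spread}. We took $k_X$ much smaller than $k_Y$ so that the first
effect is the stronger one.

\begin{lemma}\label{le:YX}
Every $S:Y_0\to X_0$ can be written as $S=S_1+S_2$ with $\rank S_1\le n/4$ and
$\|S_2\|_F\le n^{C\eps_n}\|S\|$.
\end{lemma}

\begin{proof}
Assume $\|S\|=1$. Let $j$ be the least integer with $3(3/4)^j\le1/(2\Gamma)$, and
put
\[
D=2(2b_X)^{j+1},\qquad \ell=\lceil\log_2n\rceil,\qquad
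s=\Big\lfloor\frac{K^2}{2\ell nD}\Big\rfloor,\qquad \delta=\sqrt{2n/s}.
\]
By~\eqref{eq:sizes} we have $j\le C\eps_n^2\log n$, and so $D\le n^{C\eps_n}$. For
large $n$ it follows that $1\le s\le w_X$ and $1\le\delta\le n^{C\eps_n}$.

Decoding the columns of $SA$ in $X_0$, we obtain a matrix $V$ with $PV=SA$. It has
at most $2n$ columns, each of $\ell_1$-norm at most $1$. Let $V'$ keep the $s$
entries of largest modulus in each column. Lemma~\ref{le:recovery}(b) gives
$\|V-V'\|_F\le\delta$.

We construct closed sets $\emptyset=W_0\subset W_1\subset\dots\subset W_\ell$ and
follow the matrices
\[
Z_i=P_{W_i}V=P_{W_i}SA .
\]
All their rows lie in the row space of $A$.

Suppose that $W_i$ is given. Apply Lemma~\ref{le:compress} to the columns of $V'$.
This yields a matrix $Z'$ with $Ds$-sparse columns such that
\[
\|Z_i-Z'\|_F\le\delta+\frac{\|P_{W_i}V'\|_F}{2\Gamma}
\le2\delta+\frac{\|Z_i\|_F}{2\Gamma}.
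\]
Let $I_i$ be the set of rows in which $Z'$ has more than $K$ nonzero entries.
Counting entries gives $|I_i|\le2nDs/K\le K/\ell$. In every other row $Z'$ is
$K$-sparse, so Lemma~\ref{le:spread} bounds the norm of that row of $Z_i$ by
$\Gamma$ times the norm of the same row of $Z_i-Z'$. If $\widetilde Z_i$ denotes
$Z_i$ with the rows in $I_i$ set to zero, we conclude that
\begin{equation}\label{eq:contract}
\|\widetilde Z_i\|_F\le\tfrac12\|Z_i\|_F+2\Gamma\delta .
\end{equation}

Let $W_{i+1}$ be the closure of the set of left ends of the edges that carry
$I_0\cup\dots\cup I_i$. Then $W_i\subset W_{i+1}$ and $I_i\subset J(W_{i+1})$.
Hence
\[
Z_{i+1}=P_{W_{i+1}}Z_i=P_{W_{i+1}}\widetilde Z_i ,
\]
and $\|Z_{i+1}\|_F$ is at most the right side of~\eqref{eq:contract}. Starting
from $\|Z_0\|_F\le\sqrt{2n}$, we arrive at $\|Z_\ell\|_F\le5\Gamma\delta$.

Put $S_2=P_{W_\ell}S$ and $S_1=(P-P_{W_\ell})S$. Since $Z_\ell=[S_2\ \ S_2H]$, we
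have $\|S_2\|_F\le5\Gamma\delta\le n^{C\eps_n}$. The sets $I_i$ have at most
$K\le w_X$ elements in total, so $|W_\ell|\le2w_X$ by Lemma~\ref{le:boundary}(a).
Therefore
\[
\rank S_1\le|J(W_\ell)|\le4b_Xw_X=2N_X/b_X\le n/4. \qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem~\ref{th:main}:}
Let $\Phi:X_n\to Y_n$ be an isomorphism. Restrict $\Phi$ and $\Phi^{-1}$ to the
first summands in~\eqref{eq:spaces}, and project the results onto the first
summands. This gives $T:X_0\to Y_0$ and $S:Y_0\to X_0$ with $\|T\|\le\|\Phi\|$ and
$\|S\|\le\|\Phi^{-1}\|$. The operator $I-ST$ on $X_0$ factors through the second
summand of $Y_n$, so its rank is at most $0.01n$.

Decompose $T$ and $S$ by Lemmas~\ref{le:XY} and~\ref{le:YX}. Then
\[
I-S_2T_2=(I-ST)+S_1T+S_2T_1
\]
has rank at most $0.51n$, while $\dim X_0\ge0.98n$. Thus $S_2T_2$ is the identity
on a subspace of dimension at least $0.47n$. If $(x_i)$ is an orthonormal basis of
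this subspace, then
\[
0.47n\le\sum_i\langle T_2x_i,S_2^Tx_i\rangle\le\|T_2\|_F\|S_2\|_F
\le n^{C\eps_n}\|\Phi\|\,\|\Phi^{-1}\| .
\]
This is the asserted bound on the distance.

It remains to check that the construction is explicit. For both graphs
$b^2\le\log n$. There are at most $2^{b^2}$ candidates for $Q$. For each of them,
(Q1) and (Q2) amount to $2^{O(b)}$ tests of whether a small rational matrix is
positive semidefinite. So $Q$ is found in time polynomial in $n$, and the same is
true of the graphs.

The matrices $F$ and $F'$ are rational, because $\sqrt b=8^k$. Gaussian
elimination computes $H$ in polynomial time, and also a rational matrix $B$ whose
rows are a basis of $\ker F$. Since $BP=B$ and $B$ is injective on $\ker F$, the
space generated by $B$ is isometric to $X_0$. After the $\ell_1$-summands are
added, the two generating matrices have $n+\rho N_X$ and $n+N_Y$ columns.
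\hfill$\square$

\section{Conclusion}\label{s:conclusion}

Stable sparse recovery limits the operators that can act between spaces generated
by sensing matrices. By pairing a matrix whose columns satisfy many short relations
with one whose columns satisfy none, we have obtained explicit spaces at distance
$n^{1-o(1)}$.

We have not obtained an explicit pair at distance $cn$. Our loss comes mainly from
Lemmas~\ref{le:sparse} and~\ref{le:compress}, in which each step along the graph
changes norms by a constant factor and supports by a power of $b$. Larger waveform
matrices satisfying (Q1) and (Q2) would reduce the loss, but they would not remove
it. It would also be of interest to know whether the same approach gives explicit
spaces with large basis constant, another classical product of Gluskin's
method~\cite{MTJ}.

\section*{Appendix A}

The following facts about waveforms and graphs are known.

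\begin{lemma}\label{le:bch}
Any two members of $\cB_h(q)$ with $f\ne g$ satisfy
$|\langle s_f,s_g\rangle|\le2h/\sqrt q$. If $s$ is uniformly distributed in
$\cB_h(q)$, then $\Exp\,ss^T=I/q$ and
\[
\Exp\langle s,x\rangle^{2h}\le(2h-1)!!\;q^{-h}\|x\|_2^{2h}
\qquad\text{for all }x\in\RR^q .
\]
\end{lemma}

\begin{proof}
Weil's theorem~\cite[Theorem 5.38]{LN} states that
$|\sum_\xi(-1)^{\Tr p(\xi)}|\le(\deg p-1)\sqrt q$ for every polynomial $p$ over
$\FF_q$ of odd degree. Taking $p=f-g$ gives the first claim.

The rest is the independence property of BCH codes~\cite{ABI}. Let
$O\subset\FF_q$ have even size at most $2h$. The mean of
$\prod_{\xi\in O}(-1)^{\Tr f(\xi)}$ is zero unless $\sum_{\xi\in O}\xi^d=0$ for all
odd $d<2h$. In that case, by squaring and because $|O|$ is even, the power sums
vanish for all $0\le d\le2h$. A Vandermonde determinant then forces
$O=\emptyset$. So the even moments of $\langle\sqrt q\,s,x\rangle$ up to order
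$2h$ are the same as for independent signs, and these are bounded by the Gaussian
moments.
\end{proof}

\begin{lemma}\label{le:gadget}
There are negative integer powers $\rho\le1/256$ and $\beta$ of $4$, and an integer
$k_0$, such that for every $b=64^k$ with $k\ge k_0$ the numbers $r=\rho b$ and
$t=\beta b$ are integers and matrices satisfying \textup{(Q1)} and \textup{(Q2)}
exist.
\end{lemma}

\begin{proof}
Choose the signs independently. By~\cite[Theorem 5.39]{Ver}, the singular values of
a $b\times r$ random sign matrix are within $C\sqrt r+\tau$ of $\sqrt b$, with
probability at least $1-2e^{-c\tau^2}$. For $\tau=\sqrt b/20$ and small $\rho$ this
gives (Q1).

By~\cite[Theorem 5.65]{Ver}, an $r\times4b$ random sign matrix divided by $\sqrt r$
has restricted isometry constant of order $4t$ at most $1/2$, with probability at
least $1-2e^{-cr}$, provided that $r\ge Ct\log(eb/t)$. This gives (Q2) once $\beta$
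is small in terms of $\rho$. For large $b$ the five events hold together with
positive probability.
\end{proof}

\begin{theorem}[Margulis, Gabber--Galil; see {\cite[Theorem 8.2]{HLW}}]
\label{th:margulis}
Join each $(x,y)\in\ZZ_m^2$ to the eight points $(x\pm2y,y)$, $(x\pm(2y+1),y)$,
$(x,y\pm2x)$ and $(x,y\pm(2x+1))$, counted with multiplicity. The resulting
symmetric matrix has row sums $8$. Its restriction to the vectors of mean zero has
operator norm at most $5\sqrt2$.
\end{theorem}

\section*{Appendix B}

Two standard inequalities from sparse approximation were used above.

\begin{lemma}\label{le:recovery}
\textup{(a)} If $A$ has unit columns, then
$\big|\|Au\|_2^2-\|u\|_2^2\big|\le\mu(A)\|u\|_1^2$ for every $u$.

\textup{(b)} For every vector $u$ and every integer $K\ge1$, we have
$\sigma_K(u)\le\|u\|_1/\sqrt K$.
\end{lemma}

\begin{proof}
For (a), expand $\|Au\|_2^2$ and bound each off-diagonal term by
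$\mu(A)|u_i||u_j|$. For (b), every entry outside the $K$ largest has modulus at
most $\|u\|_1/K$, so the squares of these entries add up to at most $\|u\|_1^2/K$.
\end{proof}

\end{document}
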